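\documentclass[10pt,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}

\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{nrem}{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\Aut}{Aut}
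\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\BAR}{Bar}

\begin{document}

\title{Homological vanishing for braid groups and moments of cubic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a vanishing theorem for the homology of braid groups with coefficients in direct summands of tensor powers of a braided vector space. Under a finiteness condition, the absence of coinvariants on $n-m$ strands forces the homology on $n$ strands to vanish in a range proportional to $m$. The proof rests on Krannich's canonical resolution.

The finiteness condition holds for the coefficients that govern Artin $L$-functions on Hurwitz spaces. We deduce the asymptotic formula of Conrey, Farmer, Keating, Rubinstein, and Snaith, with a power saving, for the $k$th moment of the zeta functions of cubic extensions of $\F_q(t)$, for every $k$ and every fixed $q$ that is prime to $6$ and large relative to $k$. We also prove the corresponding conjecture for quadratic characters of prime conductor, for large odd $q$.
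\end{abstract}

\maketitle

The homology of the braid groups $B_n$ stabilises with coefficients in any coefficient system of finite degree \cite{RWW,Kra}, but in a range that deteriorates as the degree grows. This is an obstacle to applications in number theory: the moments of a family of $L$-functions over $\F_q(t)$ are traces of Frobenius on homology with coefficients whose degree is proportional to $n$. For hyperelliptic curves, Miller, Patzt, Petersen, and Randal-Williams \cite{MPPRW} overcame this by comparing braid groups with their arithmetic images in symplectic groups. Together with work of Bergstr\"om, Diaconu, Petersen, and Westerland \cite{BDPW}, this proved the moment conjecture of \cite{CFKRS} for the family of all quadratic characters of a given odd degree, once $q$ is large relative to the moment. The purpose of this paper is to prove the conjecture, in the same regime, for a non-abelian family: the zeta functions of cubic fields. Our topological input is a general vanishing criterion that does not involve arithmetic groups.

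A \emph{braided vector space} is a finite-dimensional complex vector space $W$ with an automorphism $\sigma$ of $W\otimes W$ that satisfies the braid relation. The group $B_n$ then acts on $W^{\otimes n}$, and we call a representation of $B_n$ \emph{admissible} if it is a direct summand of a finite sum of copies of $W^{\otimes n}$. The coinvariants form a graded algebra
\[R=\textstyle\bigoplus_{n\ge0}H_0(B_n;W^{\otimes n}).\]
An integer $\alpha\ge1$ is a \emph{rate bound} for a connected graded algebra $R$ if $\Tor^R_j(\C,\C)$ is concentrated in degrees $\le\alpha(j-1)$ for all $j\ge2$. If there is one, then $R$ has \emph{finite rate} (cf.\ \cite{Bac}). Our first theorem is proved in Section~\ref{sec:resolution}.

\begin{bigthm}\label{thm:A}
Let $W$ be a braided vector space whose algebra of coinvariants has rate bound $\alpha$. If $M$ is an admissible representation of $B_n$ with $H_0(B_{n-m};M)=0$ for some $0\le m\le n$, then
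\[H_i(B_n;M)=0\quad\text{for }i\le\tfrac{m}{2\alpha}.\]
\end{bigthm}

The key tool is the \emph{canonical resolution} that Krannich \cite{Kra} attaches to an $E_1$-module over an $E_2$-algebra. Its spectral sequence usually serves to compare $n$ strands with $n-1$ strands. We use it to compare the chain algebra $\bA=\bigoplus_nC_*(B_n;W^{\otimes n})$ with its zeroth homology $R$. The bottom row of the spectral sequence computes the cells needed to build $R$ as an $\bA$-module, and finite rate confines these cells to a linear range. The resulting decomposition is natural in the coefficients, so it applies to each summand separately.

\begin{nrem}
The bottom row is the $\cK$-complex of Ellenberg, Venkatesh, and Westerland \cite{EVW}. Its interpretation in terms of cells, and regularity arguments of the kind we use, go back to Randal-Williams \cite{RW}; see also \cite{ETW}. The closest precursor of Theorem~\ref{thm:A} is a theorem of Ellenberg and Shusterman \cite[Thm\,1.1.1]{ES}, who treat $M=W^{\otimes n}$ for finite-dimensional $R$, with an explicit slope (see also \cite{Ma}). In our applications, $R$ is infinite-dimensional and $W^{\otimes n}$ does have homology in low degrees.
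\end{nrem}

To obtain examples, define a \emph{Hurwitz datum} to consist of a finite group $G$, a conjugation-invariant subset $\cC\subseteq G$, a finite-dimensional complex representation $\rho$ of $G$, and subspaces $(1-c)\rho\subseteq U_c\subseteq\rho$ for $c\in\cC$ that satisfy $hU_c=U_{hch^{-1}}$ for $h\in G$. In Section~\ref{sec:hurwitz}, we make the sum of exterior algebras $W=\bigoplus_{c\in\cC}\Lambda U_c$ into a braided vector space and prove the following.

\begin{bigthm}\label{thm:B}
For every Hurwitz datum, the algebra of coinvariants of $W$ has finite rate.
\end{bigthm}

The rest of the introduction describes two applications. Throughout, implied constants may depend on $q$ and on the order $k$ of the moment, but not on the genus $g$.

\subsection*{Cubic fields}
A tuple $\bc=(c_1,\ldots,c_n)$ of nontrivial elements that generate the symmetric group $\Sigma_3$ determines a triple cover $X_\bc\to\PP^1(\C)$, branched at $n$ points of $\C$ and possibly at $\infty$. The stabiliser $\Gamma_\bc\subseteq B_n$ of $\bc$ under the Hurwitz action acts on the symplectic vector space $V=H^1(X_\bc;\C)$. It therefore acts on the irreducible representation $V_\lambda$ of $\Sp(V)$ whose highest weight is a partition $\lambda=(\lambda_1\ge\lambda_2\ge\ldots)$. We write $l(\lambda)$ for the number of nonzero parts.

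\begin{bigthm}\label{thm:C}
For every $k\ge1$ there is an $\alpha\ge1$ such that, for all $\bc$ as above and all $\lambda$ with $\lambda_1\le k$,
\[H_i(\Gamma_\bc;V_\lambda)=0\quad\text{for }2\alpha i<l(\lambda)-2n_2-7,\]
where $n_2$ is the number of $3$-cycles in $\bc$.
\end{bigthm}

For $q$ prime to $6$, let $\cF_g$ be the set of isomorphism classes of cubic extensions $K/\F_q(t)$ of genus $g$ with constant field $\F_q$. The quotient of zeta functions
\[L(s,K)=\zeta_K(s)/\zeta_{\F_q(t)}(s)=\det(1-q^{1/2-s}\Theta_K)\]
is described by a conjugacy class $\Theta_K$ in $\mathrm{USp}(2g)$. Its Euler factor at a place $P$ of norm $|P|$ is $L_\theta(|P|^{-s})$, where $\theta$ is the splitting type of $P$ in $K$:
\[
\begin{array}{c|ccccc}
\theta&(111)&(21)&(3)&(1^21)&(1^3)\\\hline
L_\theta(u)&(1-u)^{-2}&(1-u^2)^{-1}&(1+u+u^2)^{-1}&(1-u)^{-1}&1\\
w_P(\theta)&1/6&1/2&1/3&|P|^{-1}&|P|^{-2}
\end{array}
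\]
The expected frequency of $\theta$ is $\pi_P(\theta)=w_P(\theta)/(1+|P|^{-1}+|P|^{-2})$. For variables $x=(x_1,\ldots,x_k)$, set
\begin{equation}\label{eq:Z}
Z(x)=\prod_P\sum_\theta\pi_P(\theta)\prod_{j=1}^kL_\theta\big((q^{-1/2}x_j)^{\deg P}\big),
\end{equation}
where $P$ runs over all places of $\F_q(t)$. The recipe of \cite{CFKRS} predicts that the shifted moments are given by
\begin{equation}\label{eq:T}
T_g(x)=\sum_{\epsilon\in\{\pm1\}^k}Z(x_1^{\epsilon_1},\ldots,x_k^{\epsilon_k})\prod_{j=1}^kx_j^{(1-\epsilon_j)g}.
\end{equation}
We will see that $Z$ continues meromorphically past the torus $|x_1|=\ldots=|x_k|=1$, and that the poles on this torus cancel in \eqref{eq:T}.

\begin{bigthm}\label{thm:D}
For every $k\ge1$ there are $q_0$ and $\delta>0$ with the following property. For every prime power $q\ge q_0$ that is prime to $6$, uniformly in real $t_1,\ldots,t_k$ as $g\to\infty$,
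\[\frac{1}{|\cF_g|}\sum_{K\in\cF_g}\prod_{j=1}^kL(\tfrac12+it_j,K)=T_g(q^{-it_1},\ldots,q^{-it_k})+O(q^{-\delta g}).\]
In particular, the average of $\zeta_K(\frac12)^k$ over $\cF_g$ is $Q_k(g)+O(q^{-\delta g})$ for a polynomial $Q_k$ of degree $k(k+1)/2$.
\end{bigthm}

Cubic function fields were counted by Datskovsky and Wright \cite{DW}. Their splitting statistics and finer counts were obtained by Wood \cite{WoodTrig}, Zhao \cite{Zhao}, and Ahlqvist \cite{Ahl}. Over $\Q$, Shankar, S\"odergren, and Templier \cite{SST} studied the first moment and deduced that $\zeta_K(\frac12)$ is negative for infinitely many cubic fields. We are not aware of an earlier asymptotic formula for the second or any higher moment of this family at the central point, over any global field. The homology of Hurwitz spaces with constant coefficients is known to stabilise in great generality by Landesman and Levy \cite{LL}, but we do not use this.

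\begin{nrem}
As in \cite{BDPW,MPPRW}, no single $q$ is shown to work for all $k$. We also do not make $q_0$ explicit. Our argument does not extend as it stands to fields of degree at least $4$: over a subdisc, such a cover can have two components of large genus, and then the hypothesis on coinvariants in Theorem~\ref{thm:A} can fail.
\end{nrem}

\subsection*{Quadratic characters of prime conductor}
For odd $q$, let $\mathcal{P}_g$ be the set of monic irreducible $f\in\F_q[t]$ of degree $2g+1$, and let $\chi_f=(\frac{f}{\cdot})$ be the quadratic character. Define $T_g^{\mathrm{pr}}$ by \eqref{eq:T}, with $Z$ replaced by the following product over the finite places:
\[Z^{\mathrm{pr}}(x)=\prod_P\frac12\sum_{\pm}\prod_{j=1}^k\big(1\pm(q^{-1/2}x_j)^{\deg P}\big)^{-1}.\]

\begin{bigthm}\label{thm:E}
For every $k\ge1$ there are $q_0$ and $\delta>0$ such that, for every odd prime power $q\ge q_0$, uniformly in real $t_1,\ldots,t_k$ as $g\to\infty$,
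\[\frac{1}{|\mathcal{P}_g|}\sum_{f\in\mathcal{P}_g}\prod_{j=1}^kL(\tfrac12+it_j,\chi_f)=T^{\mathrm{pr}}_g(q^{-it_1},\ldots,q^{-it_k})+O(q^{-\delta g}).\]
\end{bigthm}

This proves the moment conjecture of Andrade, Jung, and Shamesaldeen \cite{AJS} for large $q$. Earlier asymptotics concern the first two moments; they are due to Andrade and Keating \cite{AK} and to Bui and Florea \cite{BF}, see also \cite{Mac}. Detecting irreducible polynomials by exterior powers inside a braided vector space is an idea we take from \cite{ES}.

\tableofcontents

\section{Preliminaries}
We collect conventions and some facts about graded algebras and symplectic groups.

\subsection{Braid groups}
The standard generators of $B_n$ are $\sigma_1,\ldots,\sigma_{n-1}$. Juxtaposition gives homomorphisms $B_a\times B_b\to B_{a+b}$. Unless we say otherwise, $B_r\subseteq B_n$ is the subgroup on the first $r$ strands. It is conjugate to the subgroup on any $r$ consecutive strands. For a left representation $M$ of a group $\Gamma$, we write $M_\Gamma=H_0(\Gamma;M)$, and $C_*(\Gamma;M)$ for the normalised bar complex.

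\subsection{Algebras of finite rate}
Graded algebras are connected and finite-dimensional in each degree.

\begin{lem}\label{lem:rate}
Let $R$ be a graded algebra.
\begin{enumerate}
\item If $R$ is finite as a module over a finitely generated central graded subalgebra, then it has finite rate.
\item If $R$ has a multiplicative filtration, finite in each degree, for which $\gr R$ has finite rate, then $R$ has finite rate.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), choose a polynomial ring $S$ on finitely many generators of positive degree that surjects onto the subalgebra. For a finitely generated graded $R$-module $N$, let $t(N)$ be the largest degree in which $\bigoplus_j\Tor_j^S(\C,N)$ is nonzero. It is finite by the syzygy theorem. The module $N$ is generated in degrees $\le t(N)$, so its minimal free cover $F\to N$ over $R$ has $t(F)\le t(N)+t(R)$. By the long exact sequence, the kernel satisfies the same bound. The $j$th syzygy of $\C$ over $R$ is thus generated in degrees $\le t(\C)+j\,t(R)$, which proves (i).

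For (ii), the bar complex of $R$ has a filtration, finite in each degree, whose associated graded is the bar complex of $\gr R$.
\end{proof}

\subsection{Symplectic groups}
Let $V$ be a symplectic vector space of dimension $2g$. The irreducible representations $V_\lambda$ of $\Sp(V)$ are indexed by partitions with $l(\lambda)\le g$, and we write $\spc_\lambda$ for their characters. We use the following facts.
\begin{enumerate}
\item[(S1)] If $\lambda_1\le k$, then $V_\lambda$ is a direct summand of $(\Lambda V)^{\otimes k}=\Lambda(V^{\oplus k})$, as it occurs in the tensor product of the exterior powers given by the columns of $\lambda$. In particular, $\dim V_\lambda\le4^{kg}$.
\item[(S2)] The constituents of the restriction of $V_\lambda$ to $\Sp_{2g-2}$ have highest weights $\mu$ with $\lambda_j\ge\mu_j\ge\lambda_{j+2}$ \cite[Thm\,8.1.5]{GW}. The constituents of the restriction to $\Sp_{2g-2z}$ thus satisfy $\mu_1\le\lambda_1$ and $l(\mu)\ge l(\lambda)-2z$.
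\item[(S3)] The action of $B_{2h+1}$ on the first homology of the double cover of a disc branched at $2h+1$ points has image of finite index in $\Sp_{2h}(\Z)$ \cite{AC}. Every subgroup of finite index in $B_{2h+1}$ therefore has Zariski dense image.
\end{enumerate}

\begin{lem}\label{lem:coinv}
Let $V=V_1\perp V_2$. Suppose that a group $\Gamma$ acts trivially on $V_2$, and on $V_1$ through a Zariski dense subgroup of $\Sp(V_1)$. If $l(\lambda)>\dim V_2$, then $H_0(\Gamma;V_\lambda)=0$.
\end{lem}
\begin{proof}
The coinvariants agree with those of $\Sp(V_1)$, and these vanish by (S2).
\end{proof}

\begin{lem}\label{lem:parabolic}
Let $I$ be an isotropic subspace of dimension $z$ in a symplectic space $V'$. Let $V=I^\perp/I$, and let $\Pi\subseteq\Sp(V')$ be the pointwise stabiliser of $I$. For $\lambda_1\le k$, let $\lambda^+$ be obtained from $\lambda$ by adding $z$ parts equal to $k$. There is a $\Pi$-equivariant surjection $V'_{\lambda^+}\to V_\lambda$ whose kernel has a finite filtration with quotients of the form $V_\mu$, where $\mu_1\le k$ and $l(\mu)\ge l(\lambda)-z$.
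\end{lem}
\begin{proof}
The stabiliser of $I$ is parabolic with Levi factor $\mathrm{GL}(I)\times\Sp(V)$, and $\Pi$ is the extension of $\Sp(V)$ by its unipotent radical. The invariants of the radical in $V'_{\lambda^+}$ form the irreducible representation $\det^k\otimes V_\lambda$ of the Levi factor. As $V'_{\lambda^+}$ is self-dual, the coinvariants are isomorphic to $V_\lambda$ as a representation of $\Pi$. The composition factors of $V'_{\lambda^+}$ under $\Pi$ are the constituents of its restriction to $\Sp(V)$, so the claim follows from (S2).
\end{proof}

\section{The canonical resolution and the vanishing theorem}\label{sec:resolution}
Fix a braided vector space $W$ whose algebra of coinvariants $R$ has rate bound $\alpha$. We first analyse the canonical resolution with coefficients in $W^{\otimes n}$, and then deduce Theorem~\ref{thm:A}. The word \emph{degree} refers to the number of strands, unless it is qualified as homological.

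\subsection{The resolution}
The classifying spaces of the braid groups form an $E_2$-algebra, which we view as an $E_1$-module over itself. In degree $n$, the fibre of its canonical resolution, called the space of destabilisations, is equivalent to the semi-simplicial set with $(p-1)$-simplices $B_n/B_{n-p}$ for $1\le p\le n$ \cite[\S2.2, \S7.2]{Kra}. With $r=n-p$, the face maps are
\[d_i(bB_r)=b\,(\sigma_{r+1}\cdots\sigma_{r+i})^{-1}B_{r+1}\quad\text{for }0\le i<p.\]
This is the complex of isotopy classes of disjoint arcs from the boundary of a disc to its $n$ marked points. It is contractible for $n\ge1$ (\cite[Thm\,2.48]{Dam}, \cite[Prop.\,3.2]{HV}). Let $D(n)$ be its augmented chain complex, indexed so that $D_p(n)=\C[B_n/B_{n-p}]$ for $0\le p\le n$. Then $D(0)=\C$, and $D(n)$ is acyclic for $n\ge1$.

Adding $a$ strands on the left gives a chain map $D(n)\to D(a+n)$. It is equivariant for $B_a\times B_n$, where $B_a$ acts trivially on the source. Juxtaposition and the shuffle product therefore make
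\[\bA=\bigoplus_{n\ge0}C_*(B_n;W^{\otimes n})\quad\text{and}\quad\bK=\bigoplus_{n\ge0}C_*\big(B_n;D(n)\otimes W^{\otimes n}\big)\]
into a differential graded algebra and a left module over it. The projection $\bK\to\C$ to degree $0$ is a quasi-isomorphism of $\bA$-modules. Passing to coinvariants gives a map of algebras $\bA\to R$, and a compatible map from $\bK$ to the complex of left $R$-modules
\[\cK=\bigoplus_{n\ge0}\big(D(n)\otimes W^{\otimes n}\big)_{B_n}.\]
Explicitly, $\cK_p=R\otimes W^{\otimes p}$. Its part of degree $n=r+p$ is $(W^{\otimes n})_{B_r}$, on which $d_i$ is induced by $\sigma_{r+1}\cdots\sigma_{r+i}$.

\subsection{The bottom row}
The next lemma is a version of the null-homotopy in \cite[\S4]{EVW}.

\begin{lem}\label{lem:null}
Elements of $R$ of positive degree act trivially on $H_*(\cK)$.
\end{lem}
\begin{proof}
As $R$ is generated by $W$, it suffices to show that the multiplication $W\otimes\cK\to\cK$ is null-homotopic. Let $Y=W^{\otimes n+1}$ and $r=n-p$. In degree $n+1$, the multiplication on $W\otimes\cK_p$ is the projection $Y_{B'}\to Y_{B_{r+1}}$, where $B'=\langle\sigma_2,\ldots,\sigma_r\rangle$. The face $d_i$ on its source is induced by $\sigma_{r+2}\cdots\sigma_{r+i+1}$.

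The braid $\gamma_r=\sigma_r\cdots\sigma_1$ conjugates $B'$ to $B_r$. It thus induces a map $h\colon Y_{B'}\to Y_{B_r}$, whose target is the part of $\cK_{p+1}$ of degree $n+1$. Since $\gamma_r\in B_{r+1}$, the composite $d_0h$ is the multiplication. The identity
\[\sigma_{r+1}\cdots\sigma_{r+i+1}\,\gamma_r=\gamma_{r+1}\,\sigma_{r+2}\cdots\sigma_{r+i+1}\]
shows that $d_{i+1}h=hd_i$. Hence $dh+hd$ is the multiplication.
\end{proof}

\begin{prop}\label{prop:row}
The group $H_j(\cK)$ is concentrated in degrees $\le\alpha j$. Moreover, $H_0(\cK)=\C$ and $H_1(\cK)=0$.
\end{prop}
\begin{proof}
In degree $n\ge2$, and with $Y=W^{\otimes n}$, the complex ends with
\[Y_{B_{n-2}}\xrightarrow{1-\sigma_{n-1}}Y_{B_{n-1}}\longrightarrow Y_{B_n}\longrightarrow0.\]
This is exact because $B_{n-1}$ and $\sigma_{n-1}$ generate $B_n$. In degree $1$, the complex is the identity map of $W$. This proves the second claim.

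Since $\cK$ consists of free $R$-modules, Lemma~\ref{lem:null} gives a spectral sequence
\[E^2_{s,j}=\Tor^R_s(\C,\C)\otimes H_j(\cK)\implies H_{s+j}(\C\otimes_R\cK).\]
The module $\C\otimes_R\cK_j=W^{\otimes j}$ lies in degree $j$, and hence so does $E^\infty_{0,j}$. The differentials into $E^2_{0,j}=H_j(\cK)$ come from the positions $(s,j-s+1)$ with $s\ge2$. By induction on $j$, their sources lie in degrees at most $\alpha(s-1)+\alpha(j-s+1)=\alpha j$.
\end{proof}

We write $\BAR(-,\bA,-)$ for the normalised two-sided bar construction. It preserves quasi-isomorphisms.

\begin{prop}\label{prop:cells}
There is a degree-preserving isomorphism $H_*(\BAR(R,\bA,\C))\cong H_*(\cK)$.
\end{prop}
\begin{proof}
Consider the maps $\BAR(R,\bA,\C)\leftarrow\BAR(R,\bA,\bK)\to\cK$. The first is a quasi-isomorphism. For the second, filter $\bK$ and $\cK$ by the index $p$ of $D_p(n)$; this filtration is finite in each degree. The identity coset in $D_p(p)$ gives a map of $\bA$-modules $\bA\otimes W^{\otimes p}[p]\to\gr_p\bK$, which is a quasi-isomorphism by Shapiro's lemma. On graded pieces, the second map is therefore equivalent to $\BAR(R,\bA,\bA)\otimes W^{\otimes p}[p]\to R\otimes W^{\otimes p}[p]$, which is a quasi-isomorphism.
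\end{proof}

\subsection{The proof of Theorem~\ref{thm:A}}
We begin by making the bar construction functorial in the coefficients. For a representation $M$ of $B_n$, define
\[\mathbf{B}_n(M)=\bigoplus_{s\ge0}\ \bigoplus_{a_0+\ldots+a_s+b=n}C_*\Big(B_{a_1};\cdots C_*\big(B_{a_s};C_*(B_b;M_{B_{a_0}})\big)\cdots\Big)[s].\]
Here $a_0,b\ge0$ and $a_1,\ldots,a_s\ge1$, and $M$ is restricted to $B_{a_0}\times\ldots\times B_{a_s}\times B_b$. The differential combines the internal one with the bar differential, which merges adjacent blocks of strands. For the first two blocks it does so by passing to coinvariants, and for the others by the shuffle product. This is an additive functor of $M$ with a natural augmentation $\mathbf{B}_n(M)\to M_{B_n}$.

For $M=W^{\otimes n}$, the augmentation is the part of degree $n$ of the quasi-isomorphism $\BAR(R,\bA,\bA)\to R$. Consequently, it is a quasi-isomorphism for every admissible $M$.

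Filter $\mathbf{B}_n(M)$ by $a=n-b$, a number which the differential does not increase. The lowest step is the subcomplex $C_*(B_n;M)$. The $a$th graded piece is the total complex of
\[\mathbf{Q}_a\big(C_*(B_{n-a};M)\big),\]
where $B_{n-a}$ acts on the last $n-a$ strands and $\mathbf{Q}_a$ is the quotient of $\mathbf{B}_a$ spanned by the terms with $b=0$. Note that $\mathbf{Q}_a(W^{\otimes a})$ is the part of degree $a$ of $\BAR(R,\bA,\C)$.

\begin{lem}\label{lem:piece}
Let $M$ be admissible and $a\ge1$. If the $a$th graded piece has nonzero homology in homological degree $i+1$, then there is a $j\ge2$ with $a\le\alpha j$ and $H_{i+1-j}(B_{n-a};M)\ne0$.
\end{lem}
\begin{proof}
As a complex of $B_a$-representations, $N=C_*(B_{n-a};M)$ is a direct summand of a sum of copies of $W^{\otimes a}\otimes C_*(B_{n-a};W^{\otimes n-a})$, where $B_a$ acts trivially on the second factor. This has two consequences. First, each $H_u(N)$ is an admissible representation of $B_a$. Second, for every right exact linear functor $F$, the natural map $F(H_u(N))\to H_u(F(N))$ is an isomorphism, because it is one for the larger complex.

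The terms of $\mathbf{Q}_a$ are right exact, so we obtain a spectral sequence
\[E^2_{j,u}=H_j\big(\mathbf{Q}_a(H_u(N))\big)\implies H_{j+u}\big(\mathbf{Q}_a(N)\big).\]
If $E^2_{j,u}\ne0$, then $H_u(N)\ne0$ and, by admissibility, $H_j(\mathbf{Q}_a(W^{\otimes a}))\ne0$. By Propositions~\ref{prop:row} and~\ref{prop:cells}, the latter forces $j\ge2$ and $a\le\alpha j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We argue by induction on $i$, for all $n$, $m$, and $M$ at once. The hypothesis implies $M_{B_n}=0$, so $\mathbf{B}_n(M)$ is acyclic. Suppose that $2\alpha i\le m$ and $H_i(B_n;M)\ne0$. Then some graded piece with $a\ge1$ has homology in homological degree $i+1$. Choose $j$ as in Lemma~\ref{lem:piece} and set $u=i+1-j$. Then $0\le u<i$ and
\[a\le\alpha j\le2\alpha(j-1)=2\alpha(i-u),\quad\text{so}\quad m-a\ge2\alpha u.\]
The restriction of $M$ to $B_{n-a}$ is admissible, and it has no coinvariants on $(n-a)-(m-a)=n-m$ consecutive strands. By induction, $H_u(B_{n-a};M)=0$. This contradicts the choice of $j$.
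\end{proof}

\section{Hurwitz data}\label{sec:hurwitz}
Fix a Hurwitz datum $(G,\cC,\rho,U)$. In this section, we construct its braided vector space, prove Theorem~\ref{thm:B}, and restate Theorem~\ref{thm:A} for Hurwitz spaces.

\subsection{The braided vector space}
For a group $H$, the \emph{Hurwitz action} of $B_n$ on $H^n$ is given on adjacent entries by $\sigma(x,y)=(xyx^{-1},x)$. The set of pairs $(u,c)$ with $c\in\cC$ and $u\in U_c$ is invariant under conjugation in $\rho\rtimes G$. Over $(c,c')\in\cC^2$, and with $c''=cc'c^{-1}$, the Hurwitz move is the linear isomorphism
\begin{equation}\label{eq:move}
U_c\oplus U_{c'}\longrightarrow U_{c''}\oplus U_c,\qquad(u,u')\longmapsto\big(cu'+(1-c'')u,\ u\big).
\end{equation}
The spaces $U_\bc=U_{c_1}\oplus\ldots\oplus U_{c_n}$ thus form a $B_n$-equivariant vector bundle over the set $\cC^n$. Applying the exterior algebra to \eqref{eq:move} gives a braiding on $W=\bigoplus_{c\in\cC}\Lambda U_c$ for which
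\[W^{\otimes n}\cong\textstyle\bigoplus_{\bc\in\cC^n}\Lambda U_\bc\]
as representations of $B_n$. The group $G$ acts on $W$ compatibly with the braiding, and hence acts on $R$.

\subsection{The proof of Theorem~\ref{thm:B}}
Write $W^s=\bigoplus_c\Lambda^sU_c$. For $w\in\Lambda^sU_c$ and $w'\in W^{s'}$, formula \eqref{eq:move} gives
\[\sigma(w\otimes w')\in(-1)^{ss'}(cw')\otimes w+\textstyle\sum_{j\ge1}W^{s'+j}\otimes W^{s-j}.\]
Give $W^s$ the weight $s^2$, and filter $R$ by the spans of the monomials of at least a given total weight. This filtration is multiplicative, $G$-invariant, and finite in each degree. If $s\le s'$ and $j\ge1$, then $(s'+j)^2+(s-j)^2>s^2+s'^2$. The algebra $\bar R=\gr R$ is therefore generated by $W$ and satisfies
\begin{equation}\label{eq:relation}
ww'=(-1)^{ss'}(cw')\,w\quad\text{for }w\in\Lambda^sU_c,\ w'\in W^{s'},\ s\le s'.
\end{equation}
By Lemma~\ref{lem:rate}, the following lemma completes the proof.

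\begin{lem}
The algebra $\bar R$ is finite over a finitely generated central graded subalgebra.
\end{lem}
\begin{proof}
Let $e=2|G|$. Let $\bar R^s$ be the subalgebra generated by $W^s$, and let $Y_s\subseteq\bar R^s$ be the subalgebra generated by the powers $w^e$ with $w\in\Lambda^sU_c$ and $c\in\cC$. The algebra $Y_s$ is $G$-invariant. It is finitely generated, since its generators lie in a single degree.

By \eqref{eq:relation}, the algebra $Y_s$ commutes with $W^{s'}$ for $s'\ge s$. In particular, it is commutative. The same relation gives $vy=(cy)v$ for $y\in Y_s$ and $v\in\Lambda^tU_c$ with $t\le s$. The invariants $Y_s^G$ are thus central in $\bar R$. By Noether's theorem, $Y_s^G$ is finitely generated and $Y_s$ is finite over it.

Next, $\bar R^s$ is finite over $Y_s$. To see this, choose bases of the spaces $\Lambda^sU_c$. A monomial in these bases of length greater than $(e-1)\dim W^s$ contains some letter $w$ at least $e$ times. Relation \eqref{eq:relation} moves a letter to the right without changing it. We may therefore move $e$ occurrences of $w$ to the right end, starting with the rightmost one, so the monomial lies in $\bar R^sw^e$.

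Finally, \eqref{eq:relation} allows us to sort monomials by increasing $s$, so $\bar R=\bar R^0\bar R^1\cdots\bar R^{\dim\rho}$. Hence $\bar R$ is finite over the subalgebra generated by the $Y_s^G$.
\end{proof}

\subsection{Stabilisers}
Let $\alpha$ be a rate bound for $R$, and let $\Gamma_\bc\subseteq B_n$ be the stabiliser of $\bc\in\cC^n$.

\begin{cor}\label{cor:hurwitz}
Let $Y$ be a direct summand of a finite sum of copies of the $\Gamma_\bc$-representation $\Lambda U_\bc$, and let $0\le m\le n$. If $H_0(\Gamma_\bc\cap bB_{n-m}b^{-1};Y)=0$ for all $b\in B_n$, then $H_i(\Gamma_\bc;Y)=0$ for $2\alpha i\le m$.
\end{cor}
\begin{proof}
The representation of $B_n$ induced from $\Lambda U_\bc$ is the summand of $W^{\otimes n}$ that belongs to the orbit of $\bc$. The one induced from $Y$ is therefore admissible, and by the double coset formula it has no $B_{n-m}$-coinvariants. Now apply Theorem~\ref{thm:A} and Shapiro's lemma.
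\end{proof}

A tuple $\bc$ defines a homomorphism to $G$ from the fundamental group $\langle\gamma_1,\ldots,\gamma_n\rangle$ of the plane with $n$ punctures, where $\gamma_1\cdots\gamma_n$ is the loop around all punctures. It thus defines a local system with fibre $\rho$. We write $j_*\rho$ for the direct image of this local system on $\PP^1(\C)$.

\begin{lem}\label{lem:split}
Suppose that $U_c=(1-c)\rho$ for all $c$, and that $c_1\cdots c_n$ fixes no nonzero vector of $\rho$. Then $U_\bc\cong H^1(\PP^1;j_*\rho)\oplus\rho$ as representations of $\Gamma_\bc$, with trivial action on $\rho$.
\end{lem}
\begin{proof}
The Hurwitz action is induced by the action of $B_n$ on the fundamental group, and lifts of $\bc$ to $\rho\rtimes G$ are $1$-cocycles. So $U_\bc$ is the space of cocycles that restrict to a coboundary on each $\langle\gamma_j\rangle$. The same condition at infinity holds automatically, since $1-c_1\cdots c_n$ is invertible. The quotient of $U_\bc$ by the coboundaries is therefore the parabolic cohomology $H^1(\PP^1;j_*\rho)$. Evaluation at $\gamma_1\cdots\gamma_n$ is a $\Gamma_\bc$-invariant map $U_\bc\to\rho$ that sends the coboundary of $v$ to $(1-c_1\cdots c_n)v$. It is thus an isomorphism on coboundaries, which gives the splitting.
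\end{proof}

\section{From homology to moments}
This section contains the two steps that our applications have in common. Constants called $C$ may depend on $k$, but not on $q$ or $g$.

\subsection{Traces of Frobenius}
Let $\Conf_n$ be the scheme of monic separable polynomials of degree $n$. We fix an isomorphism $\overline{\Q}_2\cong\C$. The next lemma is standard (cf.\ \cite[\S7]{EVW} and \cite{BDPW}).

\begin{lem}\label{lem:trace}
Let $\mathcal{Y}$ be a lisse $\overline{\Q}_2$-sheaf on $\Conf_n$ over $\Z[1/r]$, where $r$ is even and prime to $q$. Suppose that $\mathcal{Y}$ is pure of weight $w$ over $\F_q$, and let $Y$ be its monodromy representation over $\C$. If $H_i(B_n;Y)=0$ for all $i$ smaller than a real number $i_0$, then
\[\Big|\sum_{f\in\Conf_n(\F_q)}\operatorname{tr}(\mathrm{Frob}_f\mid\mathcal{Y})\Big|\le2^n\dim(Y)\,q^{n+(w-i_0)/2}.\]
\end{lem}
\begin{proof}
The ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper scheme over $\Z$ \cite[Lem.\,7.6]{EVW}. The pullback of $\mathcal{Y}$ is tame along this divisor by Abhyankar's lemma, so its compactly supported cohomology is lisse over $\Z[1/r]$ \cite[4.7.1]{Katz}. Taking $\Sigma_n$-invariants, and using Artin's comparison theorem and Poincar\'e duality, we find that $H_c^{2n-i}(\Conf_{n,\overline{\F}_q};\mathcal{Y})$ has the same dimension as $H_i(B_n;Y)$. These dimensions add up to at most $2^n\dim Y$, since $B_n$ has a classifying space with at most $2^n$ cells \cite{Sal}. By \cite{Del}, the eigenvalues of Frobenius on $H_c^{2n-i}$ have absolute value at most $q^{n+(w-i)/2}$. The claim now follows from the Grothendieck--Lefschetz trace formula.
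\end{proof}

For a smooth proper family of curves, Weyl's construction gives a lisse subsheaf $\mathcal{V}_\lambda$ of the $|\lambda|$th tensor power of the relative first cohomology. It is pure of weight $|\lambda|$, and its trace at a curve over $\F_q$ with normalised Frobenius class $\Theta$ is $q^{|\lambda|/2}\spc_\lambda(\Theta)$.

\subsection{The recipe}
We now reduce the moment conjecture to a bound for long partitions and an evaluation of short coefficients. Matching the recipe with an expansion into irreducible characters follows Sawin \cite{Saw} and \cite{BDPW}.

\begin{prop}\label{prop:recipe}
Let $C\ge1$, $0<\eta\le\frac17$, and $\delta=\eta^2/2k$, and suppose that $q^\delta\ge2C$. For each $g$, let $\E_g$ be a finite linear combination of evaluations at conjugacy classes of $\mathrm{USp}(2g)$. Let $Z(x_1,\ldots,x_k)$ be a symmetric power series. Assume the following.
\begin{enumerate}
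\item The series $A(x)=Z(x)\prod_{i\le j}(1-x_ix_j)$ converges for $|x_1|,\ldots,|x_k|<q^{1/6}$.
\item We have $\E_g(\spc_\lambda)\ll C^gq^{-\eta l(\lambda)}$, uniformly for $\lambda_1\le k$.
\item The coefficients of the monomials of degree $\le\eta g$ in $\E_g\big(\prod_j\det(1-x_j\Theta)\big)-Z(x)$ are uniformly $\ll C^gq^{-\eta g}$.
\end{enumerate}
Then the function $T_g$ of \eqref{eq:T} extends continuously to the unit torus. On this torus, it is bounded by a polynomial in $g$, and uniformly
\[\E_g\big(\textstyle\prod_j\det(1-x_j\Theta)\big)=T_g(x)+O(q^{-\delta g}).\]
Moreover, $T_g(1,\ldots,1)$ is a polynomial in $g$ of degree at most $k(k+1)/2$, whose coefficient in that degree is $A(1,\ldots,1)\prod_{i\le j}\frac{2}{i+j}$.
\end{prop}
\begin{proof}
Let $\nu$ range over the partitions with at most $k$ parts, and write $e_i=\nu_i+k-i$. Set
\[\Delta(x)=\det(x_j^{k-i}-x_j^{k+i})=\prod_{i<j}(x_i-x_j)\prod_{i\le j}(1-x_ix_j)\quad\text{and}\quad\chi_\nu(x)=\frac{\det(x_j^{e_i}-x_j^{2g+2k-e_i})}{\Delta(x)}.\]
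For $\nu_1\le g$, Weyl's character formula identifies $(x_1\cdots x_k)^{-g}\chi_\nu$ with the character of $\Sp_{2k}$ of highest weight $(g-\nu_k,\ldots,g-\nu_1)$. For other $\nu$, it is zero or an irreducible character up to sign. In all cases, Weyl's dimension formula gives
\begin{equation}\label{eq:dim}
\chi_\nu(1,\ldots,1)=s_\nu(1,\ldots,1)\prod_{i\le j}\frac{2g+i+j-\nu_i-\nu_j}{i+j},
\end{equation}
where $s_\nu$ is the Schur polynomial. Hence $\chi_\nu\ll(1+g+|\nu|)^{k^2}$ on the unit torus.

The dual Cauchy identity for symplectic groups \cite[Lem.\,4]{BG} states that
\[\prod_j\det(1-x_j\Theta)=\sum_{\nu_1\le g}(-1)^{|\nu|}\spc_{\nu'}(\Theta)\chi_\nu(x),\]
where $\nu'$ is the conjugate partition, so that $l(\nu')=\nu_1$. The average we are after is thus $\sum_{\nu_1\le g}a_\nu\chi_\nu$ with $a_\nu=(-1)^{|\nu|}\E_g(\spc_{\nu'})$. Since $e_i<g+k$ when $\nu_1\le g$, the number $a_\nu$ is the coefficient of $x^e$ in the product of this average with $\Delta$.

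Let $b_\nu$ be the coefficient of $x^e$ in $\Delta Z=A\prod_{i<j}(x_i-x_j)$. By (i) and Cauchy's estimate, $b_\nu\ll q^{-|\nu|/7}$. By antisymmetry, $\Delta Z=\sum_\nu b_\nu\det(x_j^{e_i})$, which means that $A=\sum_\nu b_\nu s_\nu$. Expanding the numerator of $\chi_\nu$ by multilinearity in the columns gives
\[\Delta(x)\sum_\nu b_\nu\chi_\nu(x)=\sum_{\epsilon\in\{\pm1\}^k}\Delta(x^\epsilon)Z(x^\epsilon)\prod_j\epsilon_jx_j^{(1-\epsilon_j)(g+k)}.\]
The determinantal formula for $\Delta$ shows that $\Delta(x^\epsilon)\prod_j\epsilon_jx_j^{(1-\epsilon_j)k}=\Delta(x)$. We conclude that $T_g=\sum_\nu b_\nu\chi_\nu$. This series converges uniformly on the torus. The claims about $T_g$ follow from this and \eqref{eq:dim}.

It remains to compare the two series. If $\nu_1\le\eta g/k$, then $a_\nu-b_\nu$ is a bounded linear combination of the coefficients in (iii), because every monomial of $\Delta$ has degree at least $\binom k2$. Thus $a_\nu-b_\nu\ll C^gq^{-\eta g}$. If $\nu_1>\eta g/k$, we use $a_\nu\ll C^gq^{-\eta\nu_1}$ from (ii), together with $b_\nu\ll q^{-|\nu|/7}$. The total error is at most a polynomial in $g$ times $C^gq^{-2\delta g}\le2^{-g}q^{-\delta g}$.
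\end{proof}

\section{Cubic fields}
We prove Theorem~\ref{thm:C}, and then derive Theorem~\ref{thm:D} by checking the hypotheses of Proposition~\ref{prop:recipe}. The relevant Hurwitz datum has $G=\Sigma_3$ and $\cC=\Sigma_3\setminus\{1\}$. Its representation $\rho$ is the sum of $k$ copies of the two-dimensional irreducible representation, and $U_c=(1-c)\rho$. Let $\alpha$ be a rate bound provided by Theorem~\ref{thm:B}.

\subsection{The proof of Theorem~\ref{thm:C}}
We need a weak form of Clebsch's normal form.

\begin{lem}\label{lem:clebsch}
Every tuple of $t$ transpositions in $\Sigma_3$ is Hurwitz equivalent to one in which all entries other than the last five are equal.
\end{lem}
\begin{proof}
Hurwitz moves can carry an entry unchanged to the left or to the right, at the cost of conjugating the entries it passes. If not all entries are equal, carry two distinct adjacent entries $a,b$ to the right end. Any four of the other entries include two equal ones, which we carry to the left. Repeating this, we obtain a sequence of pairs $(\tau,\tau)$ followed by at most five entries.

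As $\tau^2=1$, there are equivalences $(\tau,\tau,c)\sim(c,\tau,\tau)\sim(c\tau c^{-1},c\tau c^{-1},c)$. A pair can therefore be conjugated by $a$ or $b$ without changing any other entry. Since $a$ and $b$ generate $\Sigma_3$, we can make all pairs equal.
\end{proof}

Let $\bc$ consist of $n_1$ transpositions and $n_2$ $3$-cycles. Write $X=X_\bc$, $\Gamma=\Gamma_\bc$, and $g$ for the genus of $X$. Let $z+1\in\{1,2,3\}$ be the number of cycles of $c_1\cdots c_n$. Define $\bc'$ by appending to $\bc$ nothing if $z=0$, a transposition if $z=1$, and a $3$-cycle if $z=2$, in such a way that the product of $\bc'$ is a $3$-cycle. Let $X'=X_{\bc'}$ and $V'=H^1(X';\C)$. By the Riemann--Hurwitz formula, $X'$ has genus $g+z$, and
\begin{equation}\label{eq:genus}
\dim V'=n_1+2n_2+z-2\le n_1+2n_2.
\end{equation}
We let $\Gamma\subseteq\Gamma_{\bc'}$ act on $V'$, and identify cohomology with homology by Poincar\'e duality.

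\begin{lem}\label{lem:big}
If $\mu_1\le k$ and $l(\mu)>2\alpha i+2n_2+7$, then $H_i(\Gamma;V'_\mu)=0$.
\end{lem}
\begin{proof}
We have $H^1(\PP^1;j_*\rho)=(V')^{\oplus k}$ for the tuple $\bc'$, and a $3$-cycle fixes no nonzero vector of $\rho$. By Lemma~\ref{lem:split} and (S1), the representation $V'_\mu$ is a summand of $\Lambda U_{\bc'}$. As a representation of $\Gamma$, the latter is a sum of copies of $\Lambda U_\bc$.

It remains to check the hypothesis of Corollary~\ref{cor:hurwitz} for $m=2\alpha i$. As $l(\mu)\le\dim V'$, the assumption and \eqref{eq:genus} imply $n_1-m>7$. Given $b\in B_n$, at least $n_1-m$ of the first $n-m$ entries of $b^{-1}\bc$ are transpositions. Carry these to the front and apply Lemma~\ref{lem:clebsch}. After multiplying $b$ on the right by an element of $B_{n-m}$, we may thus assume that the first $2h+1\le n-m$ entries of $b^{-1}\bc$ are one and the same transposition, where $2h\ge n_1-m-7$. Then
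\[bB_{2h+1}b^{-1}\subseteq\Gamma\cap bB_{n-m}b^{-1}.\]
Over a disc around the corresponding $2h+1$ branch points, $X'$ consists of a trivial sheet and a double cover of genus $h$ with connected boundary. The first homology $V_1$ of this double cover is a nondegenerate subspace of $V'$. The group $bB_{2h+1}b^{-1}$ acts trivially on $V_1^\perp$, and by (S3) it acts on $V_1$ with Zariski dense image. By \eqref{eq:genus}, we have $\dim V_1^\perp\le m+2n_2+7<l(\mu)$. The coinvariants therefore vanish by Lemma~\ref{lem:coinv}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The preimage of a disc around the first $n$ branch points is a connected subsurface of both $X$ and $X'$, of genus $g$ and with $z+1$ boundary circles. The group $\Gamma$ acts by homeomorphisms supported in it. Its complement in $X'$ is connected, because $X'$ is totally ramified at infinity. The boundary circles thus span an isotropic subspace $I\subseteq V'$ of dimension $z\le2$, which $\Gamma$ fixes pointwise. Since $X'$ has genus $g+z$, we have $I^\perp/I\cong V$. Lemma~\ref{lem:parabolic} gives an exact sequence
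\[H_i(\Gamma;V'_{\lambda^+})\longrightarrow H_i(\Gamma;V_\lambda)\longrightarrow H_{i-1}(\Gamma;N),\]
where $N$ is filtered by representations $V_\mu$ with $\mu_1\le k$ and $l(\mu)\ge l(\lambda)-2$. Suppose that $2\alpha i<l(\lambda)-2n_2-7$. The left term vanishes by Lemma~\ref{lem:big}. The right term vanishes by induction on $i$, since $2\alpha\ge2$.
\end{proof}

\subsection{Long partitions}
From now on, $q$ is prime to $6$, and $d=2g+4$ is the degree of the discriminant of a field in $\cF_g$. Call $K\in\cF_g$ \emph{exceptional} if its geometric monodromy group is cyclic. The other fields have geometric monodromy group $\Sigma_3$ and no nontrivial automorphisms.

An exceptional field is totally ramified over a reduced divisor of degree $g+2$. There are at most $2^{g+2}$ such covers over $\overline{\F}_q$ with a given branch divisor, and each has at most three forms over $\F_q$. So there are $O(2^gq^g)$ exceptional fields.

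\begin{prop}\label{prop:long}
For $\lambda_1\le k$, we have $\sum_{K\in\cF_g}\spc_\lambda(\Theta_K)\ll C^gq^{d-l(\lambda)/4\alpha}$.
\end{prop}
\begin{proof}
As $|\spc_\lambda|\le4^{kg}$ and $l(\lambda)\le g$, the exceptional fields can be ignored. Sort the others by the numbers $n_1$ and $n_2$ of simple and total branch points in the affine line over $\overline{\F}_q$. There are $O(g^2)$ possibilities, and $n=n_1+n_2$ satisfies $n\le d-n_2$.

As $\Sigma_3$ has trivial centre and only inner automorphisms, the covers of genus $g$ with given $n_1$ and $n_2$ have a fine moduli scheme over $\Z[1/6]$. This scheme is finite \'etale over $\Conf_n$ \cite[\S4]{RoW}, of degree at most $5^n$. Let $\mathcal{Y}$ be the direct image of $\mathcal{V}_\lambda$ on $\Conf_n$. Over $\C$, each component of the moduli scheme is a classifying space of a group that contains some $\Gamma_\bc$ with finite index. By Theorem~\ref{thm:C} and transfer, Lemma~\ref{lem:trace} applies with $i_0=(l(\lambda)-2n_2-7)/2\alpha$. These covers therefore contribute at most $10^n4^{kg}q^{n-i_0/2}$, and
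\[n-\frac{i_0}{2}\le d-n_2-\frac{l(\lambda)-2n_2-7}{4\alpha}\le d-\frac{l(\lambda)-7}{4\alpha}.\qedhere\]
\end{proof}

\subsection{Short coefficients}
Let $\bm=(m_1,\ldots,m_k)$ be a tuple of effective divisors on $\PP^1$ of total degree $|\bm|$. Let $a_K(\bm)$ be the product of the Dirichlet coefficients of $L(s,K)$ at the $m_j$. It is a product of local factors $a_P(\bm,\theta)$ that depend only on the splitting types, and $|a_K(\bm)|\le2^{|\bm|}$. Set
\[z(\bm)=\textstyle\prod_P\sum_\theta\pi_P(\theta)a_P(\bm,\theta),\qquad\kappa=(1+q^{-1})(1-q^{-3}),\qquad J=\lfloor g/20\rfloor.\]
Sharper counts of the following kind are known \cite{Zhao,Ahl}. We include a proof, since a crude bound suffices and we need $C$ to be independent of $q$.

\begin{prop}\label{prop:short}
For $|\bm|\le J$, we have $\sum_{K\in\cF_g}a_K(\bm)=\kappa q^d\big(z(\bm)+O(C^gq^{-J})\big)$.
\end{prop}

We may assume $g\ge20$. The groupoid of finite flat triple covers $X\to\PP^1$ is equivalent to that of pairs $(E,F)$, where $E$ is a vector bundle of rank two and $F$ is a section of $\operatorname{Sym}^3E\otimes\det E^{-1}$. Under this equivalence, $\cO_X$ pushes forward to $\cO\oplus E^\vee$ (\cite{Mir}, \cite[\S2]{Wood}). For fields in $\cF_g$, we have $E=\cO(a)\oplus\cO(b)$ with $a\le b$ and $a+b=g+2$. Then $F$ is a binary cubic form with coefficients in $\cO(2a-b)$, $\cO(a)$, $\cO(b)$, and $\cO(2b-a)$. Its discriminant is a section of $\cO(d)$, given by a quartic polynomial in the coefficients.

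The cover is regular above a place $P$ if and only if $F$ is nonzero modulo $P$ and its value at a lift of a multiple root modulo $P$ is never divisible by $P^2$ (cf.\ \cite[\S3]{BST}). We then call $F$ \emph{regular at $P$}. In this case, the splitting type of $P$ is the factorisation type of $F$ modulo $P$. If $F$ is not regular at $P$, then $P^2$ divides $\disc F$. Counting factorisations shows that, among all forms modulo $P^2$, the proportion that are regular of type $\theta$ is
\begin{equation}\label{eq:density}
(1-|P|^{-1})(1-|P|^{-2})\,w_P(\theta)=(1-\beta_P)\,\pi_P(\theta),\quad\text{where }1-\beta_P=(1-|P|^{-2})(1-|P|^{-3}).
\end{equation}

Call $E$ \emph{balanced} if $b-a\le J$. In this case $2a-b\ge8J$, so the forms make up a vector space of dimension $d+4$ that surjects onto the forms modulo any divisor of degree at most $8J$.

\begin{lem}\label{lem:bezout}
Let $E$ be balanced and $1\le j\le4J$. The proportion of forms whose discriminant vanishes to order at least two at $j$ or more points of the affine line over $\overline{\F}_q$ is at most $4^{d+1}q^{-j}$.
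\end{lem}
\begin{proof}
Over $\overline{\F}_q$, consider triples $(F,h,r)$, where $h$ is a monic polynomial of degree $j$ and $r$ is a polynomial of degree at most $d-2j$. The condition $\disc F=h^2r$ consists of $d+1$ equations of degree at most $4$. By B\'ezout's inequality, the degrees of the components of its solution set add up to at most $4^{d+1}$.

Among the forms over $\overline{\F}_q[\varepsilon]/(\varepsilon^2)$, those with zero discriminant have codimension $2$. Indeed, they form the tangent bundle of the discriminant hypersurface over its smooth locus, and the singular locus has dimension $2$. For a fixed separable $h$, the condition $h^2\mid\disc F$ thus has codimension $2j$, and it determines $r$. The components on which $h$ is generically separable therefore have dimension at most $d+4-j$.

The closures of their projections to the space of forms contain all forms in question, and they satisfy the same bounds on dimension and total degree. Finally, an affine variety of dimension $e$ and degree $D$ has at most $Dq^e$ points with coordinates in $\F_q$.
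\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:short}]
Weighting the fields by $1/|\Aut K|$ only affects exceptional ones, so it changes the sum by less than the error term. The weighted sum is a sum over $E$ of $1/|\Aut E|$ times a sum over forms.

If $2a<b$, then $F$ is reducible and does not contribute. Otherwise there are $q^{d+4}$ forms, and $|\Aut E|=(q-1)^2q^{b-a+1}$ for $a<b$. The unbalanced bundles thus contribute $O(2^Jq^{d-J})$. Summing geometric series also gives
\begin{equation}\label{eq:mass}
\sum_{E\text{ balanced}}\frac{1}{|\Aut E|}=\frac{1}{(q-1)^2(q^2-1)}+O(q^{-J}).
\end{equation}

Fix a balanced $E$. Since $H^0(E^\vee)=0$, a form that is regular everywhere defines a geometrically connected curve, and hence a field in $\cF_g$. Let $S$ be the support of $\bm$. Define $\phi(F)=\prod_{P\in S}a_P(\bm,\theta_P)$ if $F$ is regular of type $\theta_P$ at every $P\in S$, and $\phi(F)=0$ otherwise. Let $B(F)$ be the set of places outside $S$ at which $F$ is not regular. We approximate the indicator function of the condition $B(F)=\emptyset$ by
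\[\textstyle\sum_{h}\mu(h),\]
where $h$ runs over the reduced divisors of degree at most $2J$ that are supported in $B(F)$. This is exact unless the places in $B(F)$ have total degree greater than $2J$. In that case, there are two possibilities.
\begin{enumerate}
\item If $\disc F\ne0$, then the error is at most $2^d$. By Lemma~\ref{lem:bezout}, this concerns a proportion of at most $4^{d+1}q^{-2J}$ of the forms.
\item If $\disc F=0$, then the error is $O(q^{2J})$. By the same lemma, this concerns a proportion of at most $4^{d+1}q^{-4J}$ of the forms.
\end{enumerate}
For each $h$, the conditions at $S$ and $h$ are congruences modulo a divisor of degree at most $6J$, and the forms are equidistributed modulo this divisor. By \eqref{eq:density}, the average over all $F$ of $\phi(F)$ times the indicator function is therefore
\[z(\bm)\prod_{P\in S}(1-\beta_P)\sum_{\substack{\deg h\le2J\\h\text{ prime to }S}}\mu(h)\prod_{P\mid h}\beta_P+O(C^gq^{-2J})=z(\bm)\prod_P(1-\beta_P)+O(C^gq^{-2J}).\]
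Here we completed the sum over $h$ using $\beta_P\le2|P|^{-2}$. The full product equals $(1-q^{-1})(1-q^{-2})^2(1-q^{-3})$. Multiplying by $q^{d+4}$ and by \eqref{eq:mass} gives the claim.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:D}}
We apply Proposition~\ref{prop:recipe} to $\E_g(\varphi)=(\kappa q^d)^{-1}\sum_{K\in\cF_g}\varphi(\Theta_K)$ and the series \eqref{eq:Z}, with $\eta=\min(\frac1{40},\frac1{4\alpha})$.

For (i), write $L_\theta(u)=1+a_1u+a_2u^2+\ldots$. From the table in the introduction, the $\pi_P$-average of $a_1$ is $O(|P|^{-1})$, and those of $a_1^2$ and $a_2$ are $1+O(|P|^{-2})$. Put $y_j=(q^{-1/2}x_j)^{\deg P}$ and $y=\max_j|y_j|$. Multiplying the factor of \eqref{eq:Z} at $P$ by $\prod_{i\le j}(1-y_iy_j)$ thus gives $1+O(|P|^{-1}y+y^3)$. The product of these over all $P$ converges absolutely and locally uniformly for $|x_j|<q^{1/6}$. Since
\[\textstyle\prod_P(1-y_iy_j)^{-1}=(1-x_ix_j)^{-1}(1-q^{-1}x_ix_j)^{-1},\]
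this proves (i). It also shows that $A(1,\ldots,1)>0$, as all local factors are positive at that point.

Hypothesis (ii) is Proposition~\ref{prop:long}. For (iii), the coefficient of a monomial $x^e$ in $\prod_j\det(1-x_j\Theta_K)$ is $q^{-|e|/2}\sum a_K(\bm)$, where the sum runs over the at most $2^kq^{|e|}$ tuples with $\deg m_j=e_j$. The coefficient in $Z$ is the same expression with $z(\bm)$ in place of $a_K(\bm)$. For $|e|\le J$, Proposition~\ref{prop:short} shows that the averaged difference is $\ll C^gq^{-J/2}\ll C^gq^{-g/40}$.

The constants $C$ and $\eta$ depend only on $k$, so Proposition~\ref{prop:recipe} applies for all $q\ge q_0=(2C)^{1/\delta}$. By Proposition~\ref{prop:short} for $\bm=0$, we have $|\cF_g|=\kappa q^d(1+O(2^{-g}q^{-\delta g}))$. As $T_g$ grows polynomially in $g$, we may replace $\kappa q^d$ by $|\cF_g|$. The last claim of the theorem follows because $\zeta_{\F_q(t)}(\frac12)$ is a nonzero constant.\qed

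\section{Quadratic characters of prime conductor}
We close with the proof of Theorem~\ref{thm:E}. Let $q$ be odd and $n=2g+1$. Let $V$ be the representation of $B_n$ on the first cohomology of the curves $y^2=f(t)$, for $f\in\Conf_n(\C)$. Let $\mathrm{Std}$ be the $(n-1)$-dimensional standard representation of $\Sigma_n$.

\begin{prop}\label{prop:prime}
For every $k$ there is an $\alpha$ such that $H_i(B_n;V_\lambda\otimes\Lambda\,\mathrm{Std})=0$ whenever $\lambda_1\le k$ and $2\alpha i<l(\lambda)-1$.
\end{prop}
\begin{proof}
Take $G=\{\pm1\}$ and $\cC=\{-1\}$. Let $U_{-1}=\rho$ be the sum of $k$ sign representations and one trivial representation, and let $\alpha$ be a rate bound for this datum. There is only one tuple $\bc\in\cC^n$. By \eqref{eq:move}, the trivial summand of $\rho$ contributes the permutation representation to $U_\bc$. By Lemma~\ref{lem:split}, each sign summand contributes $V\oplus\C$. So $V_\lambda\otimes\Lambda\,\mathrm{Std}$ is admissible by (S1).

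Let $m=2\alpha i$, which is less than $g$, and let $2h+1$ be the largest odd number that is at most $n-m$. The pure braid group on $2h+1$ strands acts trivially on $\mathrm{Std}$. By (S3), it acts with Zariski dense image on a nondegenerate subspace of $V$ of codimension at most $m+1$, and it acts trivially on the orthogonal complement. By Lemma~\ref{lem:coinv}, the representation $V_\lambda\otimes\Lambda\,\mathrm{Std}$ has no $B_{n-m}$-coinvariants, so Theorem~\ref{thm:A} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:E}]
We have $L(s,\chi_f)=\det(1-q^{1/2-s}\Theta_f)$, where $\Theta_f$ is the normalised Frobenius class of $y^2=f(t)$. We apply Proposition~\ref{prop:recipe} to $\E_g(\varphi)=nq^{-n}\sum_{f\in\mathcal{P}_g}\varphi(\Theta_f)$ and $Z^{\mathrm{pr}}$, with $\eta=\min(\frac17,\frac1{4\alpha})$.

In the notation of the previous section, the factor of $Z^{\mathrm{pr}}$ at $P$ is $1+\sum_{i\le j}y_iy_j+O(y^4)$. This gives (i) as before.

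For $\tau\in\Sigma_n$, the number $\det(1-\tau\mid\mathrm{Std})=\sum_j(-1)^j\operatorname{tr}(\tau\mid\Lambda^j\mathrm{Std})$ equals $n$ if $\tau$ is an $n$-cycle, and vanishes otherwise. Applied to the action of Frobenius on the roots, this detects irreducible polynomials. Lemma~\ref{lem:trace} for the sheaves $\mathcal{V}_\lambda\otimes\Lambda^j\mathrm{Std}$ and Proposition~\ref{prop:prime} thus give
\[|\E_g(\spc_\lambda)|\le4^n4^{kg}q^{-(l(\lambda)-1)/4\alpha},\]
which is (ii).

For (iii), let $m=m_1\cdots m_k$ be a product of monic polynomials, of total degree at most $g$. If $m$ is a square, then $\chi_f(m)=1$ for all $f\in\mathcal{P}_g$. If not, then $f\mapsto(\frac fm)$ is a nontrivial Dirichlet character, and Weil's bound gives $\sum_{f\in\mathcal{P}_g}\chi_f(m)\ll gq^{n/2}$. The series $Z^{\mathrm{pr}}$ is the sum of $\prod_j(q^{-1/2}x_j)^{\deg m_j}$ over the tuples whose product is a square. Moreover, $nq^{-n}|\mathcal{P}_g|=1+O(q^{-n/2})$. The coefficients in (iii) are therefore $\ll g^2q^{g/2-n/2}\ll g^2q^{-g/2}$.

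Proposition~\ref{prop:recipe} now applies for large $q$, and the same estimate for $|\mathcal{P}_g|$ lets us replace the factor $nq^{-n}$ by $|\mathcal{P}_g|^{-1}$.
\end{proof}

\begin{thebibliography}{MPPRW}
\small
\bibitem[AC]{AC} N. A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. 54 (1979).
\bibitem[Ahl]{Ahl} V. Ahlqvist, \emph{On the counting function of cubic function fields}, preprint (2025).
\bibitem[AJS]{AJS} J. Andrade, H. Jung, and A. Shamesaldeen, \emph{The integral moments and ratios of quadratic Dirichlet $L$-functions over monic irreducible polynomials in $\F_q[T]$}, Ramanujan J. 56 (2021).
\bibitem[AK]{AK} J. Andrade and J. Keating, \emph{Mean value theorems for $L$-functions over prime polynomials for the rational function field}, Acta Arith. 161 (2013).
\bibitem[Bac]{Bac} J. Backelin, \emph{On the rates of growth of the homologies of Veronese subrings}, Lecture Notes in Math. 1183 (1986).
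\bibitem[BDPW]{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen, and C. Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.
\bibitem[BST]{BST} M. Bhargava, A. Shankar, and J. Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. 193 (2013).
\bibitem[BF]{BF} H. Bui and A. Florea, \emph{Moments of Dirichlet $L$-functions with prime conductors over function fields}, Finite Fields Appl. 64 (2020).
\bibitem[BG]{BG} D. Bump and A. Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. 265 (2006).
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. Farmer, J. Keating, M. Rubinstein, and N. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[Dam]{Dam} C. Damiolini, \emph{The braid group and the arc complex}, Master's thesis, Leiden (2013).
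\bibitem[DW]{DW} B. Datskovsky and D. Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988).
\bibitem[Del]{Del} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980).
\bibitem[ES]{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.
\bibitem[ETW]{ETW} J. Ellenberg, T. Tran, and C. Westerland, \emph{Fox--Neuwirth--Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
\bibitem[EVW]{EVW} J. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016).
\bibitem[GW]{GW} R. Goodman and N. Wallach, \emph{Symmetry, representations, and invariants}, Grad. Texts in Math. 255 (2009).
\bibitem[HV]{HV} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. 17 (2017).
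\bibitem[Kat]{Katz} N. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79 (1980).
\bibitem[Kra]{Kra} M. Krannich, \emph{Homological stability of topological moduli spaces}, Geom. Topol. 23 (2019).
\bibitem[LL]{LL} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, preprint (2025).
\bibitem[Ma]{Ma} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\F_q[t]$}, arXiv:2606.26440.
\bibitem[Mac]{Mac} J. Macmillan, \emph{The mixed second moment of quadratic Dirichlet $L$-functions with prime conductors}, arXiv:2608.25721.
\bibitem[MPPRW]{MPPRW} J. Miller, P. Patzt, D. Petersen, and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.
\bibitem[Mir]{Mir} R. Miranda, \emph{Triple covers in algebraic geometry}, Amer. J. Math. 107 (1985).
\bibitem[RW]{RW} O. Randal-Williams, \emph{Homology of Hurwitz spaces and the Cohen--Lenstra heuristic for function fields}, S\'eminaire Bourbaki, Ast\'erisque 422 (2020).
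\bibitem[RWW]{RWW} O. Randal-Williams and N. Wahl, \emph{Homological stability for automorphism groups}, Adv. Math. 318 (2017).
\bibitem[RoW]{RoW} M. Romagny and S. Wewers, \emph{Hurwitz spaces}, S\'emin. Congr. 13, Soc. Math. France (2006).
\bibitem[Sal]{Sal} M. Salvetti, \emph{The homotopy type of Artin groups}, Math. Res. Lett. 1 (1994).
\bibitem[Saw]{Saw} W. Sawin, \emph{A representation theory approach to integral moments of $L$-functions over function fields}, Algebra Number Theory 14 (2020).
\bibitem[SST]{SST} A. Shankar, A. S\"odergren, and N. Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv:2107.10900.
\bibitem[Wo1]{Wood} M. M. Wood, \emph{Parametrizing quartic algebras over an arbitrary base}, Algebra Number Theory 5 (2011).
\bibitem[Wo2]{WoodTrig} M. M. Wood, \emph{The distribution of the number of points on trigonal curves over $\F_q$}, Int. Math. Res. Not. (2012).
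\bibitem[Zha]{Zhao} Y. Zhao, \emph{On sieve methods for varieties over finite fields}, PhD thesis, University of Wisconsin--Madison (2013).
\end{thebibliography}

\end{document}
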